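\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\renewcommand{\H}{{\mathbb H}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cc}{{\mathsf c}}
\newcommand{\cs}{{\mathsf s}}
\newcommand{\hh}{{\mathsf h}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\hat}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
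\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Near soliton wave maps without symmetry]
{Global existence and relaxation of near soliton wave maps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider wave maps from $\R^{2+1}$ to $\S^2$ whose data are small, compactly
supported perturbations of the degree one harmonic map. No symmetry is assumed.
We prove that for all directions of perturbation outside a half-hyperplane the
solution is global, and the soliton spreads at the universal rate
$t\,e^{-(1+o(1))\sqrt{\log t}}$. For all directions outside a hyperplane this
holds both forward and backward in time. In particular, within this class the
data which blow up have density zero at the soliton.
\end{abstract}

\maketitle

\section{Introduction}

We study wave maps $u:\R^{2+1}\to\S^2\subset\R^3$, that is, solutions of
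\begin{equation}\label{wm}
u_{tt}-\Delta u=Lu,\qquad L=|\nabla u|^2-|u_t|^2 .
\end{equation}
The energy
\[
E=\int_{\R^2}e\,dx,\qquad e=\tfrac12(|u_t|^2+|\nabla u|^2),
\]
is conserved and scale invariant. We identify $\R^2$ with $\C$ and set
\[
Q(x)=\frac{(2x_1,\,2x_2,\,1-|x|^2)}{1+|x|^2},\qquad
Q_{a,z}(x)=Q\Big(\frac{x-a}{z}\Big),\qquad a\in\C,\ z\in\C\setminus\{0\}.
\]
Among maps of degree one the least energy is $4\pi$. It is attained exactly by
the solitons $AQ_{a,\lambda}$ with $A\in SO(3)$ and $\lambda>0$. A solution of
degree one with $E-4\pi\ll1$ is close to a soliton at each time, so it has a
center $a(t)$ and a length scale $\lambda(t)$; see Section~\ref{s:par}.

Bejenaru, Krieger and Tataru \cite{BKT} posed the problem of describing
$\lambda(t)$ (their parameter is the reciprocal of ours). They separated four
scenarios:
\begin{itemize}
\item \emph{Type 1:} the soliton collapses in finite time.
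\item \emph{Type 2:} it collapses in infinite time.
\item \emph{Type 3:} it relaxes, i.e.\ $\lambda(t)\to\infty$ as $t\to\infty$.
\item \emph{Type 4:} $\lambda(t)$ stays bounded above and below.
\end{itemize}
For localized co-rotational perturbations of $Q$ they conjectured that a
hypersurface of Type 4 data has Type 1 on one side and Type 3 on the other, and
they constructed a codimension two family of Type 4 solutions.

Much is now known in the co-rotational class. Type 1 solutions were found by
Krieger, Schlag and Tataru \cite{KST}, and for high equivariance by Rodnianski
and Sterbenz \cite{RS}. Rapha\"el and Rodnianski \cite{RR} obtained an open set
of co-rotational data for which
\begin{equation}\label{rr}
\lambda(t)\approx (T-t)\,e^{-\sqrt{|\log (T-t)|}},
\end{equation}
and Kim \cite{Kim} identified the constant. Jendrej, Lawrie and Rodriguez
\cite{JLR} related the blow-up rate to the radiation. Pillai \cite{P1,P2}
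constructed global solutions which concentrate, relax or oscillate, among them
solutions with $\lambda(t)=t^\alpha$ for small $|\alpha|$. Soliton resolution
was proved in \cite{DKMM,JL}.

Without symmetry, solutions with $E<4\pi$ are global by the theorems of Tao
\cite{Tao} and Sterbenz and Tataru \cite{ST}, and in degree zero the threshold
is $8\pi$ \cite{LO}. In degree one, Grinis \cite{Gr} and Duyckaerts, Jia, Kenig
and Merle \cite{DJKM} describe the solution near a singularity, if there is one.
Krieger, Miao and Schlag \cite{KMS} study non-equivariant perturbations of the
finite regularity solutions of \cite{KST}. These works do not say what a typical
small perturbation of $Q$ does. To our knowledge, no open set of non-symmetric
data of nonzero degree was known to give global solutions.

We answer this question for localized perturbations. The answer depends on one
complex number, the \emph{resonant moment} of the initial velocity,
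\begin{equation}\label{bdef}
b(f)=-\int_{\R^2} f\cdot r\partial_rQ\,dx-i\int_{\R^2}f\cdot\partial_\theta Q\,dx .
\end{equation}

\begin{theorem}\label{t:intro}
Let $f_0,f_1\in C_c^\infty(\R^2;\R^3)$ be tangent to $\S^2$ along $Q$, and let
$u$ be the wave map with data
\[
u_0=\frac{Q+sf_0}{|Q+sf_0|},\qquad u_1=s\big(f_1-(f_1\cdot u_0)u_0\big).
\]
If $b(f_1)\notin(-\infty,0]$, then for all small $s>0$ the solution is smooth
for all $t\ge0$, and
\begin{equation}\label{law}
\lambda(t)=t\,\exp\Big(-\sqrt{\log t}+O\big((\log t)^{1/4}\big)\Big),
\qquad t\to\infty .
\end{equation}
If $b(f_1)\notin\R$, then $u$ is smooth on all of $\R^{2+1}$, and the same law
holds in both time directions.
\end{theorem}

A quantitative version, with smallness measured only in the energy norm, is
stated in Section~\ref{s:setup}.

Thus the picture proposed in \cite{BKT} is special to the co-rotational class.
There $b$ is real, and the half-line $b<0$, where collapse is expected, accounts
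for half of the directions. Without symmetry it has codimension one, and almost
every direction is of Type 3. We prove nothing about the data for which $b$ is
very close to that half-line. In particular we do not decide whether an
individual solution from \cite{RR} is stable under general perturbations.

The reason for the theorem is that the scale and the phase of the soliton
combine into the complex parameter $z$. Formally, $z$ leaves the point $1$ along
a straight line in the direction of $b$, and this line misses the origin unless
$b\le 0$. Such motions go back to the moduli space approximation \cite{Ward}. A
related effect of the phase is known for the Landau--Lifshitz and Schr\"odinger
flows \cite{BW,MRR}. The difficulty is that the direction of $z$ is a resonance
and not an eigenfunction. For a perturbation of size $\eps$, the radiation
carries $\log(1/\eps)$ times more energy than the motion of $z$, and we have to
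follow $z$ for all time.

We use no spectral theory for the linearized operator. Up to time
$\eps^{-1-\nu}$ we rely on two conservation laws, a rotational charge and a
virial identity, in which the uncontrolled part of the radiation is either
negligible or has a good sign. Virial identities were used to control the scale
of co-rotational solitons in \cite{JLR}. For later times we pass to
hyperboloids, where \eqref{wm} is a damped flow whose monotone energy is the one
used in \cite{ST}. We show that this flow has a trapping region, in which it
behaves like a gradient flow. Rates of the form $e^{-c\sqrt\tau}$ are familiar
for the harmonic map heat flow near a concentrating bubble \cite{Ru}. The null
structure enters only through the space-time div-curl argument of Evans
\cite{Ev} and of Freire, M\"uller and Struwe \cite{FMS}.

\subsection{Notations}
We write $r=|x|$ and $p=Q(\infty)=(0,0,-1)$. For $v\in\R^3$ we put
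$v^\flat=v^1-iv^2$. With $g(x)=2/x$ we have
\begin{equation}\label{Qform}
\begin{gathered}
Q_{a,z}^\flat=\frac{2z\,\overline{(x-a)}}{|z|^2+|x-a|^2},\qquad
|Q_{a,z}-p|^2=\frac{4|z|^2}{|z|^2+|x-a|^2},\\
|\nabla Q_{a,z}|^2=\frac{8|z|^2}{(|z|^2+|x-a|^2)^2},\qquad
\hat g(\xi)=-\frac{4\pi i}{\xi},
\end{gathered}
\end{equation}
where $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and $\xi=\xi_1+i\xi_2$. The
gradient $\nabla$ is spatial, and $P_u$ is the projection onto $T_u\S^2$.
Implicit constants may depend on the radius $R$ of the support of the
perturbation. They never depend on the parameters $\kappa,\nu$ of
Section~\ref{s:flat}.

\section{The gauge derivative and the conservation laws}

For a map $f:\R^2\to\S^2$ let
\[
w=w[f]=\partial_1f+f\times\partial_2f,\qquad q=f\cdot(\partial_1f\times\partial_2f).
\]
The field $w$ is the non-symmetric form of the gauge derivative in
\cite{GKT,BKT}, and it vanishes on solitons. We have
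\begin{equation}\label{bog}
|\nabla f|^2=2q+|w|^2,\qquad qf=\partial_1f\times\partial_2f,\qquad
\int q\,dx=4\pi\deg f .
\end{equation}
So for a wave map of degree one, $E-4\pi=\frac12\int(|u_t|^2+|w|^2)\,dx$. The
local form of this conservation law is
\begin{equation}\label{excess}
\tfrac12\partial_t(|u_t|^2+|w|^2)=\partial_1(u_t\cdot w)-\partial_2\big(u_t\cdot(u\times w)\big).
\end{equation}
The rotations of the target give the current
$F=(-u\times u_t,\,u\times\partial_1u,\,u\times\partial_2u)$, for which
\begin{equation}\label{noether}
\partial_\gamma F^\gamma=0,\qquad F^\gamma\times\partial_\gamma u=-Lu
\qquad(\text{sum over }\gamma=0,1,2).
\end{equation}
For a weight $\psi(x)$, the stress-energy tensor gives
\begin{equation}\label{vir}
\begin{split}
\frac{d}{dt}\int\psi e\,dx&=-\int u_t\cdot(\nabla\psi\cdot\nabla u)\,dx,\\
\frac{d^2}{dt^2}\int\psi e\,dx&=\int\partial_i\partial_j\psi\,
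\big(\partial_iu\cdot\partial_ju-\tfrac12\delta_{ij}L\big)dx .
\end{split}
\end{equation}

\subsection{Setup of the problem}\label{s:setup}
Fix $R\ge1$. We call $(u_0,u_1)$ \emph{admissible} if it is smooth, takes values
in $T\S^2$, and equals $(Q,0)$ for $r\ge R$. We set
\[
\eps=\big(\|\nabla(u_0-Q)\|_{L^2}^2+\|u_1\|_{L^2}^2\big)^{1/2},\qquad
\ell=\log(1/\eps),\qquad b=b(u_1).
\]
For small $\eps$ the map $u_0$ has degree one, and as long as $u$ is smooth,
\begin{equation}\label{small}
\|u_t\|_{L^2}+\|w\|_{L^2}\les\eps,\qquad u=Q\ \text{ for } r\ge R+|t| .
\end{equation}
With $\phi=u^\flat$, the momentum and the third component of the charge,
\begin{equation}\label{PJ}
\mathcal P=-\int u_t\cdot\nabla u\,dx=O(\eps),\qquad
\mathcal J=\Im\int\bar\phi\,\phi_t\,dx=\Im b+O(\eps^2),
\end{equation}
are conserved. Our main result is the following.

\begin{theorem}\label{t:main}
For every $R\ge1$ there are $c,C,\eps_0>0$ with the following property. Let
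$(u_0,u_1)$ be admissible with $0<\eps\le\eps_0$, and assume that
\begin{equation}\label{hyp}
|b|\ge\eps^{1+c},\qquad |\arg b|\le\pi-\frac{C}{\sqrt{\log(1/\eps)}} .
\end{equation}
Then the solution is smooth on $[0,\infty)\times\R^2$, its scale satisfies
\eqref{law}, and $a(t)/t$ has a limit as $t\to\infty$.
\end{theorem}

For the data of Theorem~\ref{t:intro} we have $\eps\approx s$ and
$b=s\,b(f_1)+O(s^2)$, and time reversal changes $b$ into $-b$. So
Theorem~\ref{t:intro} follows from Theorem~\ref{t:main}.

\begin{remark}
If $|\Im b|\ge C'\eps\ell^{-1/2}$ with $C'$ large, then \eqref{hyp} holds for
both $b$ and $-b$. Hence \emph{every} admissible datum with small $\eps$ lies
within $O(\eps\ell^{-1/2})$ of an open set of admissible data whose solutions
are smooth on $\R^{2+1}$. Moreover, take any finite dimensional space of pairs
$(f_0,f_1)$ on which $\Im b(f_1)$ does not vanish identically. In its ball of
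radius $s$, the perturbations which lead to blow-up lie in a slab of relative
volume $O(|\log s|^{-1/2})$.
\end{remark}

\begin{remark}
For co-rotational data, the equation $b=0$ is to leading order the second of the
two nonresonance conditions in \cite{BKT}.
\end{remark}

Section~\ref{s:par} defines the soliton parameters and states the results we
quote. In Section~\ref{s:flat} we show that up to time $\eps^{-1-\nu}$ the
soliton does not collapse, and that it starts to grow almost linearly.
Section~\ref{s:hyp} contains the estimates on hyperboloids. In
Section~\ref{s:end} we show that this growth forces the solution into the
trapping region, and we derive \eqref{law}.

\section{The soliton parameters}\label{s:par}

\subsection{Rigidity}
We use the following theorem of Bernand-Mantel, Muratov and Simon \cite{BMS};
see also \cite{Top}.

\begin{theorem}\label{t:rig}
For every $f\in\dot H^1(\R^2;\S^2)$ of degree one there are $A\in SO(3)$,
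$a\in\C$ and $\lambda>0$ such that
$\|\nabla(f-AQ_{a,\lambda})\|_{L^2}\les\|w[f]\|_{L^2}$.
\end{theorem}

We fix such a soliton for each $f$, and call $a$ the \emph{center} and $\lambda$
the \emph{scale} of $f$. The next lemma shows that the choice is immaterial. For
a disc $B$ let $\osc(f,B)=\inf_{c\in\R^3}|B|^{-1/2}\|f-c\|_{L^2(B)}$.

\begin{lemma}\label{l:osc}
Let $c_1>0$, and let $f$ have degree one with $\|w[f]\|_{L^2}$ small enough.
Then $\osc(f,B(a,\lambda))\ges1$. Conversely, if $\osc(f,B(x_0,r_0))\ge c_1$
then $r_0\approx\lambda$ and $|x_0-a|\les\lambda$, with constants depending on
$c_1$. In particular, if $f'$ is another such map and
$\|f-f'\|_{L^2}\ll\lambda$, then $\lambda'\approx\lambda$ and
$|a-a'|\les\lambda$.
\end{lemma}

\begin{proof}
By Poincar\'e's inequality, the oscillations of $f$ and $Q_{a,\lambda}$ on any
disc differ by $O(\|w[f]\|_{L^2})$. The function $\osc(Q_{a,\lambda},B(0,1))$ is
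positive, and tends to zero when $(a,\lambda)$ leaves every compact set.
\end{proof}

Along a smooth solution the scale therefore changes by at most a bounded factor
over short times. This is all the continuity that our bootstrap arguments need.
When $f$ is close to $p$ far away, we can remove the rotation $A$ at the cost of
a logarithm.

\begin{lemma}\label{l:norm}
Let $\delta$ be small and $l=\log(1/\delta)$. Let $f$ have degree one, with
$\|w[f]\|_{L^2}\les\delta$, $\lambda\ge\delta^2$, $\lambda+|a|\le\delta^{-1/2}$,
and $|f-p|\les\delta$ for $r\ge\delta^{-2}$. Then there is $z$ with
$|z|=\lambda$ such that $\cQ=Q_{a,z}$ and $\eta=f-\cQ$ satisfy
\begin{equation}\label{eta1}
|\nabla\eta|\le G+C\delta l\,|\nabla\cQ|\quad\text{with }\|G\|_{L^2}\les\delta,
\qquad |B|^{-1/4}\|\eta\|_{L^4(B)}\les\delta l,
\end{equation}
for every disc $B\subset B(0,\delta^{-3})$ of radius at least $\delta^2$.
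\end{lemma}

\begin{proof}
Let $\eta_0=f-AQ_{a,\lambda}$, and let $c$ be its mean on $B(a,\lambda)$. Since
$|f|=1$, Poincar\'e's inequality shows that the mean of
$\big|2c\cdot AQ_{a,\lambda}+|c|^2\big|$ on this disc is $O(\delta)$. The
functions $1,Q^1,Q^2,Q^3$ are linearly independent on the unit disc, so
$|c|\les\delta$. Any disc $B$ as above is joined to $B(a,\lambda)$ by a chain of
$O(l)$ discs, consecutive ones being nested and of comparable size. Hence the
$L^4$ average of $\eta_0$ on $B$ is $O(\delta l)$. Taking $B$ in the region
$r\ge\delta^{-2}$ we get $|Ap-p|\les\delta l$. So $A$ is within $O(\delta l)$ of
a rotation about $p$, and that rotation maps $Q_{a,\lambda}$ to some $Q_{a,z}$.
\end{proof}

Summing over dyadic annuli around $a$ we also obtain
\begin{equation}\label{eta2}
\int|\eta|^k|\nabla\cQ|^2dx\les(\delta l)^k\quad(k=2,4),\qquad
\int_{r<\delta^{-3}}|\eta||\nabla\cQ|\,dx\les\lambda\delta l^2 .
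\end{equation}

The next lemma expresses the logarithmic inertia of $z$.

\begin{lemma}\label{l:comp}
Let $r_0\ge2|z|$, and suppose that
$d=\|Q_{a,z}-Q_{a',z'}\|_{L^2(B(a,r_0))}\ll|z|$. Then
$|a-a'|+|z-z'|\sqrt{\log(r_0/|z|)}\les d$.
\end{lemma}

\begin{proof}
We may take $a=0$ and $z=1$. The map $(a',z')\mapsto Q_{a',z'}\in L^2(B(0,2))$
is an injective immersion, and degenerating parameters have only constant
limits. Hence $|a'|+|z'-1|\les d$. For $r\ge2$ this gives
$(Q_{a',z'}-Q)^\flat=(z'-1)g+O(d\,r^{-2})$, and we integrate the square over
$2\le r\le r_0$.
\end{proof}

\subsection{Two nonlinear tools}
The first is the small energy theorem of Tao \cite{Tao}, in the local form that
follows from the finite speed of propagation; see \cite[Section 1.1]{ST}.

\begin{theorem}\label{t:tao}
Let $u$ be a smooth wave map in a neighborhood of the set
$\{|x-x_0|\le t_0-t,\ t_1\le t<t_0\}$. If the energy in one time section of this
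cone is below an absolute constant, then $u$ extends smoothly to a neighborhood
of $(t_0,x_0)$.
\end{theorem}

The second is the form of the div-curl lemma used in \cite{Ev,FMS}.

\begin{lemma}\label{l:dc}
Let $\mathcal B$ be a ball of fixed size in $\R_t\times\R^2_x$. Let
$F\in L^2(2\mathcal B;\R^3)$ be divergence free, let $f\in H^1(2\mathcal B)$,
and let $\varphi$ be Lipschitz and supported in $\mathcal B$. Then
\[
\Big|\iint\varphi\,F^\gamma\partial_\gamma f\,dxdt\Big|\les
\sup_t\|\nabla_{t,x}\varphi(t)\|_{L^2_x}\,
\|F\|_{L^2(2\mathcal B)}\|\nabla_{t,x}f\|_{L^2(2\mathcal B)} .
\]
\end{lemma}

\begin{proof}
Write $F$ as the curl of a field in $H^1(2\mathcal B)$. Cut off this field, and
also $f$ minus its mean, outside $\mathcal B$. By \cite{CLMS}, the norm of
$F^\gamma\partial_\gamma f$ in the Hardy space $\mathcal H^1(\R^3)$ is then
bounded by the product of the two $L^2$ norms. On every ball of radius $s$ in
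$\R^3$ we have
$s^{-1}\iint|\nabla_{t,x}\varphi|^2\le2\sup_t\|\nabla_{t,x}\varphi(t)\|^2_{L^2}$.
By Poincar\'e's inequality this bounds the $BMO$ norm of $\varphi$, and we
conclude by duality \cite{FS}.
\end{proof}

\subsection{A rough bound}
As long as the solution with admissible data is smooth, and $t\ge0$,
\begin{equation}\label{rough}
\lambda(t)+|a(t)|\les1+\eps t .
\end{equation}
Indeed $\|u(t)-Q\|_{L^2}\les\eps(1+t)$, while $Q$ has small oscillation on large
discs. So the bound for $\lambda$ follows from Lemma~\ref{l:osc}. Next, for
every $r_0\ge R+t$,
\begin{equation}\label{com}
\int_{r<r_0}x\,e\,dx=t\mathcal P+O(\eps).
\end{equation}
Take $r_0=2(|a|+\lambda+R+t)$. Since
$\|e-\frac12|\nabla Q_{a,\lambda}|^2\|_{L^1}\les\eps$, the left side is
$4\pi a+O(\lambda+\eps r_0)$. This gives the bound for $a$.

\section{The evolution up to time $\eps^{-1-\nu}$}\label{s:flat}

Our goal here is to prove the following.

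\begin{proposition}\label{p:flat}
There is a constant $C_0$ such that for every small $\kappa>0$ there are
$\nu\in(0,\kappa)$ and $C_*$ with the following property. Suppose that $\eps$ is
small enough, and that
\begin{equation}\label{hyp2}
|b|\ge\eps^{1+\kappa\nu},\qquad d:=\dist\big(b,(-\infty,0]\big)\ge C_*\ell^{-1/2}|b| .
\end{equation}
Then $u$ is smooth for $0\le t\le\eps^{-1-\nu}$, and $\lambda(t)\ge\eps^\nu$
there. Moreover there is a time $t_*$ such that
\begin{equation}\label{growth}
\eps^{-\nu/4}\le\eps t_*\le\eps^{-\nu/3},\qquad
\lambda(t_*)\ge(\eps t_*)^{1-C_0\kappa}.
\end{equation}
\end{proposition}

We put
\[
\Lambda=\eps^{-\nu},\qquad T=\Lambda/\eps,\qquad \rho=\Lambda^{-100}/\eps .
\]
We write $\tO(X)$ for a quantity bounded by $\Lambda^MX$, with $M$ an absolute
constant. We take $\nu/\kappa$ so small that every term $\tO(\eps^{\kappa/8})$
below is less than $\Lambda^{-200}$, and then we take $\eps$ small.

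Until Section~\ref{s:boot} we work on an interval $[0,T_1]\subset[0,T]$ on which
$u$ is smooth and $\lambda(t)\ge\Lambda^{-1}$. By \eqref{rough} we have
$\lambda+|a|\les\Lambda$. Lemma~\ref{l:norm} with $\delta=\eps$ gives, at each
time,
\[
u=\cQ+\eta,\qquad \cQ=Q_{a,z},\qquad \|\nabla\eta\|_{L^2}\les\eps\ell .
\]
We never differentiate $a$, $z$ or $\eta$ in time in this section. For $r\ge2T$
we have $u=Q$, hence $|\eta|+r|\nabla\eta|\les\Lambda/r$.

\subsection{The parameters}
Let $\beta=\mathcal P/4\pi=O(\eps)$. We have
\[
e=\tfrac12|\nabla\cQ|^2+\nabla\cQ\cdot\nabla\eta+\tfrac12(|\nabla\eta|^2+|u_t|^2),
\]
and therefore $\int_{r<2T}(x-a)e\,dx=\tO(\eps)$. Also
$\int_{r<2T}e\,dx=4\pi+O(\eps^2)$. So \eqref{com} gives
\begin{equation}\label{center}
a=\beta t+\tO(\eps).
\end{equation}

Next we define a smooth substitute for $z$. On the annulus
$\mathcal A=\{\eps^{-\kappa}<r<\eps^{\kappa-1}\}$ we have
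$\|g\|^2_{L^2(\mathcal A)}=8\pi(1-2\kappa)\ell$. Let
\[
\zeta(t)=1+\frac1{8\pi(1-2\kappa)\ell}\int_{\mathcal A}(\phi-Q^\flat)\,\bar g\,dx,
\qquad\text{so that }\zeta(0)=1 .
\]
For $r\ge\eps^{-\kappa}$ we have $\cQ^\flat-zg=\tO(r^{-2})$, and
$\|\eta\|_{L^2(\mathcal A)}=\tO(\eps^\kappa)$ by \eqref{eta1}. Hence
\begin{equation}\label{zeta}
\zeta-z=\tO(\eps^\kappa).
\end{equation}

Fix a smooth positive function $\omega_0$ which equals $1$ on $[0,2]$, is
proportional to $r^{-1/2}$ for large $r$, and satisfies
$-\frac12\omega_0\le r\omega_0'\le0$. Set
\[
\omega(r)=\omega_0(r/\rho),\qquad \alpha=-\tfrac12r\omega' .
\]
Then $\alpha$ is supported in $r\ge2\rho$, and
$\omega/4\le\omega-3\alpha\le\omega$. We measure the kinetic energy in the frame
of the soliton by
\[
K(t)=\int(\omega-3\alpha)|u_t+\beta\cdot\nabla u|^2dx+\eps^2\Lambda^{-100},\qquad
K_1(t)=\int_0^tK\,ds .
\]
Since $\|\beta\cdot\nabla u\|_{L^2(\mathcal A)}=\tO(\eps^{1+\kappa})$, the
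Cauchy--Schwarz inequality gives
\begin{equation}\label{zdot}
8\pi(1-2\kappa)\ell\,|\dot\zeta|^2\le\int_{\mathcal A}|u_t|^2dx\le K\les\eps^2 .
\end{equation}
The effect of the past motion of $\zeta$ will be measured by
\[
\Gamma(t)=\int_0^t\frac{|\dot\zeta(s)|}{\rho+t-s}\,ds .
\]
The kernel has integral $O(\nu\ell)$ on $[0,T]$, so
\begin{equation}\label{Gamma}
\Gamma\les\eps\sqrt\ell,\qquad \int_0^t\Gamma^2ds\les\nu^2\ell\,K_1(t),\qquad
\int_0^t|\dot\zeta|\,\Gamma\,ds\les\nu K_1(t).
\end{equation}

\subsection{The field far from the soliton}
At low frequencies the soliton acts as a dipole of strength $\zeta$. Let
\[
\cc(t,k)=\int_0^t\cos((t-s)k)\,\dot\zeta(s)\,ds,\qquad
\cs(t,k)=\int_0^t\sin((t-s)k)\,\dot\zeta(s)\,ds .
\]
Both are $O(\Lambda)$, and by Plancherel's theorem
\begin{equation}\label{planch}
\int_0^\infty(|\cc|^2+|\cs|^2)\,dk\les\int_0^t|\dot\zeta|^2ds\les K_1/\ell .
\end{equation}
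Define $v_0$ by $\hat v_0(t,\xi)=-\hat g(\xi)\,\cc(t,|\xi|)$. The classical
formula
\[
\int_0^\infty J_1(kr)\frac{\sin ks}{k}\,dk=\frac{m_r(s)}{r},\qquad
m_r(s)=s-\sqrt{(s^2-r^2)_+},
\]
shows that
\begin{equation}\label{v0}
\int_0^tv_0(s,x)\,ds=-g(x)\int_0^tm_r(t-s)\,\dot\zeta(s)\,ds .
\end{equation}
Here $0\le m_r(s)\le2r^2/(r+s)$, $m_r(0)=0$ and $\|m_r'\|_{L^1}=2r$. In
particular
\begin{equation}\label{v0b}
\|v_0(\cdot,x)\|_{L^2(0,t)}\le4\|\dot\zeta\|_{L^2(0,t)},\qquad
v_0=(1-\zeta)g\ \text{ for }r>t .
\end{equation}
Let $h$ be the $\R^3$-valued function with $h^\flat=\zeta g$ and $h^3=0$, and let
\[
v=u-p-h .
\]
For $r\ge\rho$ we have $v=\eta+\tO(\eps^\kappa r^{-1})$, by \eqref{zeta}.

\begin{lemma}\label{l:dip}
For $|\xi|\le k_0:=\eps^{1-\kappa/4}$ we have
\begin{equation}\label{low}
\hat\phi=\hat g\,(\zeta-\cc)+\tO(\eps^{3\kappa/4}|\xi|^{-1}),\qquad
\hat\phi_t=\hat g\,|\xi|\,\cs+\tO(\eps^{3\kappa/4}).
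\end{equation}
Moreover
\begin{equation}\label{ext}
\|v^\flat-v_0\|_{L^2(r\ge\rho)}+\|v^3\|_{L^2(r\ge\rho)}=\tO(\eps^{\kappa/8}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{bog}, $Lu=2\,\partial_1u\times\partial_2u+(|w|^2-|u_t|^2)u$, and
$-\Delta\cQ=2\,\partial_1\cQ\times\partial_2\cQ$. Hence
\[
Lu=-\Delta\cQ+2\partial_1(\eta\times\partial_2\cQ)+2\partial_2(\partial_1\cQ\times\eta)
+2\,\partial_1\eta\times\partial_2\eta+(|w|^2-|u_t|^2)u .
\]
By \eqref{eta2} and \eqref{small}, the Fourier transform of the last four terms
is $\tO(\eps|\xi|+\eps^2)$. The function $-\Delta\cQ^\flat=|\nabla\cQ|^2\cQ^\flat$
is odd about $a$ and decays like $r^{-5}$. Its Taylor expansion on the Fourier
side is
\begin{equation}\label{taylor}
|\xi|^2\hat{\cQ^\flat}=-4\pi iz\bar\xi+\tO(|\xi|^2),\qquad\text{that is,}\qquad
\hat{\cQ^\flat}=z\hat g+\tO(1).
\end{equation}
Thus $f=\phi-Q^\flat$ satisfies
\[
(\partial_t^2+|\xi|^2)\hat f=(\zeta-1)|\xi|^2\hat g+\tO(\eps^2+\eps^\kappa|\xi|+|\xi|^2),
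\]
and $\hat f(0),\hat f_t(0)=O(\eps)$. The solution with zero data and with only
the first term on the right is $\hat g(\zeta-1-\cc)$. Its time derivative is
$\hat g|\xi|\cs$. For $|\xi|\le k_0$ the time integral of the error term is
$\tO(\eps^{3\kappa/4})$, and Duhamel's formula gives \eqref{low}.

By \eqref{low}, \eqref{taylor} and \eqref{zeta},
$\hat{\eta^\flat}-\hat v_0=\tO(\eps^{3\kappa/4}|\xi|^{-1})$ for $|\xi|\le k_0$.
So the low frequency part of $\eta^\flat-v_0$ is $\tO(\eps^{1+\kappa/2})$ in
$L^\infty$, and $\tO(\eps^{\kappa/2})$ in $L^2(r\le2T)$. The high frequency part
of $\eta$ has $L^2$ norm at most
$k_0^{-1}\|\nabla\eta\|_{L^2}=\tO(\eps^{\kappa/4})$. By \eqref{planch}, that of
$v_0$ has $L^2$ norm $\les(K_1/k_0)^{1/2}=\tO(\eps^{\kappa/8})$. This proves the
bound for $v^\flat-v_0$ in $\rho\le r\le2T$. For $r\ge2T$ we have
$v^\flat-v_0=Q^\flat-g=O(r^{-3})$. Finally $v^3=\frac12|u-p|^2$, which is
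$\tO(\eps)$ in $L^2(r\ge\rho)$ by \eqref{eta1}.
\end{proof}

\subsection{The virial identity}
Let $\psi$ be radial with $\psi(0)=0$ and $\psi'=r\omega$. Put
\[
Y(t)=\int\psi\,e\,dx-2\pi|\beta|^2t^2 .
\]

\begin{lemma}\label{l:vir}
On $[0,T_1]$ we have
\begin{align}
Y&=4\pi\ell\,|\zeta|^2(1+O(\nu)),\label{Y0}\\
|\dot Y|&\les|\zeta|\sqrt{\ell K}+\eps\Lambda^{-40},\label{Y1}\\
\dot Y&\ge\Re b+(1-C\nu)K_1-C|\zeta|\Gamma-\eps\Lambda^{-40}.\label{Y2}
\end{align}
\end{lemma}

\begin{proof}
For $r\le2T$ we have $r\omega\les(\rho T)^{1/2}\le\Lambda^{-49}\eps^{-1}$ and
$\psi\les\Lambda^{-48}\eps^{-2}$. Together with the explicit bound for $\eta$ in
$r\ge2T$, this gives
$\int\psi(|\nabla\eta|^2+|u_t|^2)\,dx\le\Lambda^{-47}$. By \eqref{Qform},
\[
\tfrac12\int\psi|\nabla\cQ|^2dx=2\pi|a|^2+4\pi|z|^2\big(\log(\rho/|z|)+O(1)\big).
\]
The cross term is $O(\Lambda^{-22})$ by Cauchy--Schwarz. Since
$\Lambda^{-1}\le|z|\les\Lambda$, the bound \eqref{Y0} follows from
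\eqref{center} and \eqref{zeta}.

For \eqref{Y1} we use \eqref{vir} and split $x=a+(x-a)$:
\[
\dot Y=-\int\omega\,u_t\cdot(a\cdot\nabla u)\,dx-4\pi|\beta|^2t
-\int\omega\,u_t\cdot\big((x-a)\cdot\nabla(\eta+\cQ)\big)dx .
\]
The first integral contributes $a\cdot\mathcal P+\tO(\eps^2)$, which cancels the
second term up to $\tO(\eps^2)$. The part with $\nabla\eta$ is
$O(\eps\ell\Lambda^{-49})$. In the part with $\nabla\cQ$ we write
\begin{equation}\label{split}
u_t=(u_t+\beta\cdot\nabla u)-\beta\cdot\nabla\cQ-\beta\cdot\nabla\eta .
\end{equation}
The first piece gives $O(|z|\sqrt{\ell K})$. The second gives an integrand which
is odd about $a$ on $B(a,\rho)$, so it contributes $\tO(\eps^2)$. So does the
third.

We turn to \eqref{Y2}. By \eqref{vir} we have $\dot Y(0)=\Re b+O(\eps^2)$ and
\[
\ddot Y+4\pi|\beta|^2=\int(\omega-\alpha)|u_t|^2dx
-\int\alpha\big(|u_r|^2-r^{-2}|u_\theta|^2\big)dx .
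\]
The function $h$ is conformal, so $|h_r|^2=r^{-2}|h_\theta|^2$. After an
integration by parts in the terms which are linear in $v$,
\[
\int\alpha\big(|u_r|^2-r^{-2}|u_\theta|^2\big)dx\le
\int\alpha|\nabla v|^2dx+\Re\Big(\bar\zeta\int\Theta\,v^\flat dx\Big).
\]
Here $\Theta$ is independent of time, is supported in $r\ge2\rho$, and satisfies
$|\Theta|\les\omega r^{-3}$. Since $h$ is harmonic, $u_{tt}-\Delta v=Lu$ for
$r>0$. Multiplying by $\alpha v$ we get
\[
\int\alpha|\nabla v|^2=\int\alpha\,u_t\cdot(u_t-h_t)-\frac{d}{dt}\int\alpha\,u_t\cdot v
+\frac12\int\Delta\alpha\,|v|^2+\int\alpha\,v\cdot Lu .
\]
We use $u_t\cdot(u_t-h_t)\le2|u_t|^2+\frac14|h_t|^2$ and
$\int\alpha|h_t|^2\les|\dot\zeta|^2$. We also have
\[
\int(\omega-3\alpha)|u_t|^2=\int(\omega-3\alpha)|u_t+\beta\cdot\nabla u|^2
+2\beta\cdot\mathcal P-\int|\beta\cdot\nabla\cQ|^2+\tO(\eps^3),
\]
where $2\beta\cdot\mathcal P-\int|\beta\cdot\nabla\cQ|^2=4\pi|\beta|^2$.
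Altogether,
\begin{equation}\label{Ydd}
\begin{split}
\ddot Y\ge{}&K-2\eps^2\Lambda^{-100}-C|\dot\zeta|^2+\frac{d}{dt}\int\alpha\,u_t\cdot v
-\frac12\int\Delta\alpha\,|v|^2\\
&-\Re\Big(\bar\zeta\int\Theta\,v^\flat\Big)-\int\alpha\,v\cdot Lu .
\end{split}
\end{equation}
We integrate over $[0,t]$, and consider the last four terms in turn.

The first vanishes at time zero. By \eqref{eta1} it is bounded at time $t$ by
\[
\|u_t\|_{L^2}\|\alpha v\|_{L^2(r\le2T)}\les\eps\cdot\eps\ell(\rho T)^{1/2}
\le\eps\ell\Lambda^{-49}.
\]

For the second, $|\Delta\alpha|\les\omega r^{-2}1_{r\ge\rho}$, and this function
has a bounded integral. By \eqref{ext} and \eqref{v0b} the contribution is
$O(K_1/\ell)+\tO(\eps^{1+\kappa/4})$.

In the third we replace $v^\flat$ by $v_0$. Since $\|\Theta\|_{L^2}\les\rho^{-2}$,
this costs $\tO(\eps^{1+\kappa/8})$. By \eqref{v0},
$\int\Theta v_0\,dx=\dot Z$, where $Z(0)=0$ and
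\[
|Z(t)|\les\int_{r\ge\rho}\frac{\omega}{r^4}\int_0^t\frac{r^2|\dot\zeta(s)|}{r+t-s}\,ds\,dx
\les\Gamma(t).
\]
We integrate by parts in time and use \eqref{Gamma}. The contribution is
$O(|\zeta|\Gamma+\nu K_1)$.

For the fourth, note that at each time
$\|\nabla_{t,x}u\|_{L^2(r\ge\rho)}=\tO(\eps)$, and that $v$ and
$\nabla_{t,x}v$ are $\tO(\eps)$ in $L^2$ of every unit disc in $r\ge\rho$. We
take a partition of unity on space-time balls of unit size. The balls within
distance $O(1)$ of the times $0$ and $t$ contribute $\tO(\eps^2)$ in total,
because $v$ is bounded. On the others we use \eqref{noether} and
Lemma~\ref{l:dc}, with $\varphi$ a cutoff times a component of $\alpha v$. Their
total contribution is
$\tO(\eps)\int_0^t\|\nabla_{t,x}u\|^2_{L^2(r\ge\rho)}ds=\tO(\eps^2)$.

Since $\int_0^t|\dot\zeta|^2\les K_1/\ell\le\nu K_1$, this proves \eqref{Y2}.
\end{proof}

\subsection{The charge}
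The next estimate says that the radiation carries off very little of the charge.

\begin{lemma}\label{l:charge}
On $[0,T_1]$ we have
\begin{equation}\label{J}
|\Im b|\les|\zeta|\big(\sqrt{\ell K}+\Gamma\big)+K_1/\ell+\eps\Lambda^{-40}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi=\chi(\rho|D|)$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$
and supported in $[0,2]$. We split $\phi=\Pi\phi+(1-\Pi)\phi$ in the definition
\eqref{PJ} of $\mathcal J$. By \eqref{low},
\[
\int\overline{\Pi\phi}\,\phi_t\,dx=
8\pi\int_0^\infty\chi(\rho k)\,\overline{(\zeta-\cc)}\,\cs\,dk+\tO(\eps^{1+3\kappa/4}).
\]
Since $|\int_0^\infty\chi(\rho k)\sin(sk)\,dk|\les(\rho+s)^{-1}$, the term with
$\zeta$ is $O(|\zeta|\Gamma)$. The term with $\cc$ is $O(K_1/\ell)$ by
\eqref{planch}.

Next, $\|(1-\Pi)\eta\|_{L^2}\les\rho\eps\ell$, so this part contributes
$O(\eps\ell\Lambda^{-100})$. The function $(1-\Pi)\cQ^\flat$ is odd about $a$,
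and
\[
|(1-\Pi)\cQ^\flat|\les\frac{|z|}{|z|+|x-a|}\cdot\frac{\rho}{\rho+|x-a|}.
\]
We pair it with the three terms in \eqref{split}. The first gives
$O(|z|\sqrt{\ell K})$, the second gives zero by parity, and the third gives
$\tO(\eps^2)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:flat}}\label{s:boot}

\subsubsection*{The soliton does not collapse}
Let $H=\sqrt{\ell K}+\Gamma$. By \eqref{zdot} and \eqref{Gamma},
\[
H\les\eps\sqrt\ell,\qquad\int_0^tH^2ds\les\ell K_1(t).
\]
From \eqref{Y1} and \eqref{Y2} we get
$\Re b+\frac12K_1\le C|\zeta|H+C\eps\Lambda^{-40}$. This bounds both
$(\Re b)_+$ and $K_1$. Inserting the latter bound in \eqref{J},
\[
d\le(\Re b)_++|\Im b|\les|\zeta|H+|b|/\ell+\eps\Lambda^{-40}.
\]
By \eqref{hyp2} the last two terms are much smaller than $d$. Hence
\begin{equation}\label{key}
d\les|\zeta|H\qquad\text{on }[0,T_1].
\end{equation}
In particular $|\zeta|\ges\Lambda^{-\kappa}/\ell$, so $\lambda\ge\Lambda^{-1/2}$.
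This improves our assumption on $\lambda$. While $\lambda\ge\Lambda^{-1}$, the
energy in discs of radius $\ll\Lambda^{-1}$ is small, and Theorem~\ref{t:tao}
continues the solution. So we can take $T_1=T$.

\subsubsection*{The soliton turns outward}
Let $t_1=\Lambda^{2\kappa}/\eps$, so that $t_1|b|\ge\Lambda^\kappa$. We claim that
\begin{equation}\label{turn}
K_1(t_1)\ge|b|/\nu .
\end{equation}
By \eqref{zdot},
\begin{equation}\label{cs}
|\zeta(t)-1|^2\le\frac{tK_1(t)}{8\pi(1-2\kappa)\ell}.
\end{equation}
If \eqref{turn} fails, then $|\zeta(t)|^2\les1+t|b|/(\nu\ell)$ on $[0,t_1]$, and
\eqref{key} gives
\[
d^2\,\frac{\nu\ell}{|b|}\log\Big(1+\frac{t_1|b|}{\nu\ell}\Big)
\les d^2\int_0^{t_1}\frac{dt}{|\zeta|^2}\les\ell K_1(t_1)\le\frac{\ell|b|}{\nu}.
\]
The logarithm is at least $\kappa\nu\ell/2$. So
$d^2\les|b|^2/(\kappa\nu^3\ell)$, which contradicts \eqref{hyp2} if $C_*$ is
large.

\subsubsection*{The soliton grows}
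Let $K_2(t)=\int_0^tK_1$, and let $t\ge t_1$. Then $tK_1(t)\ge\Lambda^\kappa$, so
\eqref{cs} and \eqref{Y0} give
\[
Y(t)\le\tfrac12(1+C\kappa)\,tK_1(t),\qquad
\sup_{[0,t]}|\zeta|^2\les tK_1(t)/\ell .
\]
By the second bound and \eqref{Gamma}, $\int_0^t|\zeta|\Gamma\les\nu\,tK_1(t)$.
Integrating \eqref{Y2} over $[0,t]$ and using \eqref{turn} we obtain
\begin{equation}\label{Ylow}
Y(t)\ge K_2(t)-C\nu\,tK_1(t).
\end{equation}
The two bounds for $Y$ imply $tK_2'\ge(2-C\kappa)K_2$. As
$K_2(2t_1)\ge t_1|b|\ge1$, we conclude that
\[
K_2(t)\ge(t/2t_1)^{2-C\kappa},\qquad 2t_1\le t\le T .
\]
On the other hand $K_2\les(\eps t)^2$. So $tK_2'>10K_2$ cannot hold on the whole
interval $\Lambda^{1/4}\le\eps t\le\Lambda^{1/3}$. Let $t_*$ be a point of this
interval where it fails. There \eqref{Ylow} gives $Y\ge K_2/2$. Since
$t_*/t_1\ge(\eps t_*)^{1-8\kappa}$, the bound \eqref{growth} follows from
\eqref{Y0} and \eqref{zeta}. \qed

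\section{The evolution on hyperboloids}\label{s:hyp}

\subsection{The damped flow}
Let $t_0=1/\eps$ and $\tau_0=\log t_0$. For $\tau\ge\tau_0$ we parametrize the
hyperboloid $\cH_\tau$ by the unit disc $\D$:
\[
t+t_0=e^\tau\frac{1+|y|^2}{1-|y|^2},\qquad x=e^\tau\frac{2y}{1-|y|^2}.
\]
In this section $\nabla$, $\Delta$ and $w$ refer to the variable $y$. Let
$\sigma=2/(1-|y|^2)$. We write $\|\cdot\|$ for the norm of $L^2(\D,dy)$, and
$\|\cdot\|_\H$, $\langle\cdot,\cdot\rangle_\H$ for the norm and inner product of
$L^2(\D,\sigma^2dy)$. The equation becomes
\begin{equation}\label{damp}
\sigma^2(u_{\tau\tau}+u_\tau)-\Delta u=(|\nabla u|^2-\sigma^2|u_\tau|^2)u .
\end{equation}
Outside a compact part of $\cH_\tau$ we have $u=Q(x)$, where
$1/x=\frac12e^{-\tau}(1/y-\bar y)$. So $u$ is smooth up to $\partial\D$ and
equals $p$ there. We extend it by $p$ outside $\D$, and obtain a map of degree
one. The excess energy
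\[
\cE(\tau)=\tfrac12\|u_\tau\|_\H^2+\tfrac12\|w\|^2
\]
satisfies
\begin{equation}\label{diss}
\cE'=-\|u_\tau\|_\H^2\ge-2\cE .
\end{equation}
We also use $N=\frac12\|u-p\|^2_\H=\int(1-p\cdot u)\sigma^2dy$. We pair
\eqref{damp} with $p$, and note that
$\int(p\cdot u)\,q\,dy=0$, this being the integral of a linear function over
$\S^2$. This gives
\begin{equation}\label{Nid}
N''+N'=\int_\D(p\cdot u)\big(\sigma^2|u_\tau|^2-|w|^2\big)dy .
\end{equation}

Suppose that $\cE$ is small, and let $AQ_{a,\lambda}$ be the soliton that
Theorem~\ref{t:rig} assigns to $u(\tau)$. We define the \emph{hyperbolic scale}
$\mu(\tau)$ by
\[
8\pi\mu^2=\int_{\C\setminus\D}|\nabla Q_{a,\lambda}|^2dy .
\]
Since $\nabla u=0$ outside $\D$, we have $\mu\les\sqrt\cE$. It follows that
$a\in\D$ and $\mu\approx\lambda/(1-|a|)$. Lorentz transformations which fix the
vertex $(-t_0,0)$ act as automorphisms of $\D$. They preserve \eqref{damp} and
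the family of solitons, and so they preserve $\cE$, $N$ and $\mu$.

\subsection{The main estimate}
The next proposition says that, unless the energy dissipates at a definite rate,
almost all of it is the cost $8\pi\mu^2$ of fitting the soliton to the boundary
condition.

\begin{proposition}\label{p:loc}
Let $u$ be smooth for $\tau$ in an interval $J$ of length at most $3$. Put
\[
\delta^2=\sup_J\cE,\qquad l=\log(1/\delta),\qquad \cD=\int_J\|u_\tau\|_\H^2\,d\tau .
\]
Assume that $\delta$ is below an absolute constant, and that
$\mu\ge\delta^{1.01}$ on $J$.

a) On $J$, $\mu$ varies by $O(\delta/\sqrt l)$, the center moves a hyperbolic
distance $O(\delta)$, and
\begin{equation}\label{Nmu}
\sqrt N=\mu\sqrt{16\pi\log(1/\mu)}+O(\delta).
\end{equation}

b) If $|J|\ge1$, $J'$ is the middle third of $J$, and $\mu_0$ is any value of
$\mu$ on $J$, then
\begin{equation}\label{equi}
\int_{J'}\Big|\|w\|^2-16\pi\mu_0^2\Big|+\Big|\int_\D(p\cdot u)|w|^2dy-16\pi\mu_0^2\Big|\,d\tau
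\les\delta\sqrt{\cD}+\frac{\delta^2}{\sqrt l}.
\end{equation}
All constants are absolute.
\end{proposition}

\begin{proof}
By \eqref{diss}, $\cE\approx\delta^2$ on $J$. We translate $\tau$ so that $J$
starts at $0$. After an automorphism of $\D$ we may assume that
$|a(0)|\les\delta$.

\smallskip
\emph{Step 1: modulation.} As long as $|a|\le1/2$ we have $\lambda\approx\mu$,
and Lemma~\ref{l:norm} provides a complex scale, which we call $m$. It satisfies
$\delta^{1.01}\les|m|\les\delta$. Let $|\tau-\tau'|\le\delta^{0.98}$. Then
$\|u(\tau)-u(\tau')\|\les\delta^{1.98}\ll|m|$, so by Lemma~\ref{l:osc} the two
solitons have comparable scales, and centers within $O(|m|)$ of each other. By
\eqref{eta1} they differ by $O(\delta^{1.98})$ in $L^2(B(a,\delta^{0.99}))$.
Lemma~\ref{l:comp} gives
\[
|a(\tau)-a(\tau')|+\sqrt l\,|m(\tau)-m(\tau')|\les\delta^{1.98}.
\]
By iteration, $|a|\les\delta$ on $J$, and $m$ varies by $O(\delta/\sqrt l)$.
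Since $\mu=|m|(1+O(\delta))$, this proves the first two claims of a).

We now replace $(a,m)$ by its piecewise linear interpolant on a grid of step
$\approx\delta^{0.98}$, or by a constant if $J$ is shorter than that. This
changes $a$ and $m$ by $O(\delta^{0.97}|m|)$, and it ensures that
$|a'|+\sqrt l\,|m'|\les\delta$. For $\cQ=Q_{a,m}$ and $\eta=u-\cQ$, the bounds
\eqref{Qform}, \eqref{eta1} and \eqref{eta2} give, at each time,
\begin{equation}\label{hb}
\begin{gathered}
\|\partial_\tau\cQ\|+\|\nabla\eta\|_{L^1(\D)}+\|\nabla\eta\|_{L^2(1/4<|y|<1)}\les\delta,\\
\|\eta\|+\|\nabla\eta\|+\|u-p\|+\||\eta|\nabla\cQ\|\les\delta^{0.9},\\
\||\eta|^2\nabla\cQ\|+\||\eta|\nabla\cQ\|_{L^1(\D)}\les\delta^{1.8}.
\end{gathered}
\end{equation}

Let $\hh$ be the harmonic function in $\D$ which equals $\cQ-p$ on $\partial\D$.
On the boundary $1/(y-a)=\bar y+O(\delta)$. So, in $C^1(\overline\D)$,
\begin{equation}\label{hh}
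\hh^\flat=2m\bar y+O(\delta^2),\qquad \hh^3=O(\delta^2),\qquad
\partial_\tau\hh=O(\delta).
\end{equation}
The functions $\eta+\hh$ and $\cQ-p-\hh$ vanish on $\partial\D$. We use Hardy's
inequality near $\partial\D$, and in the interior we use the embedding
$W^{1,1}_0\subset L^2$ or \eqref{Qform}. This gives
\begin{equation}\label{Hb}
\begin{gathered}
\|\eta+\hh\|_\H+\|\partial_\tau(\cQ-\hh)\|_\H\les\delta,\\
\|\cQ-p-\hh\|_\H=|m|\sqrt{32\pi\log(1/|m|)}+O(\delta).
\end{gathered}
\end{equation}
Adding the two functions we obtain \eqref{Nmu}.

\smallskip
\emph{Step 2: the set where $\eta$ is large.} Let $\vartheta\ge0$ be a smooth
cutoff, supported in the interior of $J$ and equal to $1$ on $J'$. We claim that
\begin{equation}\label{cubic}
\iint\vartheta\,|\eta|^2|w|^2dyd\tau\les\delta\sqrt\cD+\delta^{2.7}.
\end{equation}
For each $\tau$ the map $\cQ$ is harmonic. So, by \eqref{damp}, the field
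\[
F=e^\tau\big(-\sigma^2u\times u_\tau,\ u\times\nabla u-\cQ\times\nabla\cQ\big)
\]
is divergence free in $(\tau,y)$. Its spatial part is
$e^\tau(u\times\nabla\eta+\eta\times\nabla\cQ)$. Let $\chi(y)\ge0$ be a cutoff
equal to $1$ for $|y|\le1/2$ and supported in $|y|<3/4$. Lemma~\ref{l:dc} and
\eqref{hb} give
\[
\Big|\iint\vartheta\chi\,\eta\cdot(F^\gamma\times\partial_\gamma\eta)\,dyd\tau\Big|
\les\delta^{2.7}.
\]
The term $\gamma=0$ is $O(\delta\sqrt\cD)$. For the other two we use
$u\cdot\eta=\frac12|\eta|^2$ and $u\cdot\nabla\eta=-\eta\cdot\nabla\cQ$, and find
\[
e^{-\tau}\sum_{j=1,2}\eta\cdot(F^j\times\partial_j\eta)
=-\tfrac12|\eta|^2|\nabla\eta|^2+O\big(|\eta|^2|\nabla\cQ||\nabla\eta|\big).
\]
The error has integral $O(\delta^{2.7})$. Since
$|w|\les|\nabla\eta|+|\eta||\nabla\cQ|$, this proves the part of \eqref{cubic}
where $|y|\le1/2$.

We cover the rest of $\D$ by discs $B_j$ of radius $r_j\approx\dist(B_j,\partial\D)$,
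whose doubles lie in $1/4<|y|<1$ and have bounded overlap. We rescale each of
them to unit size, and repeat the argument with $\cQ$ replaced by $p$. Here
\[
(u-p)\cdot(F^\gamma\times\partial_\gamma u)
=-\tfrac12e^\tau|u-p|^2\big(|\nabla u|^2-\sigma^2|u_\tau|^2\big)
\]
in the original variables. In $1/4<|y|<1$, the functions $\nabla u$,
$\sigma u_\tau$ and $\sigma(u-p)$ are $O(\delta)$ in $L^2$, the last by Hardy's
inequality. So the error on $B_j$ is
$O(\delta)\int_J\int_{2B_j}(|\nabla u|^2+\sigma^2|u_\tau|^2)$. Summing over $j$,
\[
\iint_{|y|\ge1/2}\vartheta\,|u-p|^2|\nabla u|^2dyd\tau\les\cD+\delta^3 .
\]
In this region $|\eta|\le|u-p|+C\delta$. Since $\cD\le\delta^2$, the bound
\eqref{cubic} follows.

\smallskip
\emph{Step 3: equipartition.} Let $X=P_u(\eta+\hh)=P_u(\hh-\cQ)$. This is a
tangent field which vanishes on $\partial\D$. By \eqref{Hb},
$\|X\|_\H+\|\partial_\tau X\|_\H\les\delta$. For such a field
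\[
\int\nabla u\cdot\nabla X\,dy=\int w\cdot\bar DX\,dy,\qquad
\bar DX:=P_u\partial_1X+u\times\partial_2X .
\]
We pair \eqref{damp} with $\vartheta X$ and integrate by parts in $\tau$:
\begin{equation}\label{test}
\iint\vartheta\,w\cdot\bar DX\,dyd\tau
=\int\big\langle u_\tau,\partial_\tau(\vartheta X)-\vartheta X\big\rangle_\H d\tau
=O(\delta\sqrt\cD).
\end{equation}
For any $V$ we have
$\bar D(P_uV)=P_u\partial_1V+u\times\partial_2V-(u\cdot V)w$. Since
$w[\cQ]=0$,
\[
P_u\partial_1\cQ+u\times\partial_2\cQ=P_u(\eta\times\partial_2\cQ)=O(|\eta|^2|\nabla\cQ|).
\]
The last bound holds because the cross product of two tangent vectors is normal,
while the normal components of $\eta$ and $\partial_2\cQ$ are $O(|\eta|^2)$ and
$O(|\eta||\nabla\cQ|)$. Next, $(p\times V)^\flat=iV^\flat$, so by \eqref{hh}
$(\partial_1\hh+p\times\partial_2\hh)^\flat=4m+O(\delta^2)$. Using
$u\cdot\cQ=1-\frac12|\eta|^2$ and \eqref{hb}, we arrive at
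\[
\int w\cdot\bar DX\,dy=\|w\|^2-\frac12\int|\eta|^2|w|^2dy
+4\Re\Big(\bar m\int w^\flat dy\Big)+O(\delta^{2.7}).
\]
The mean of $w$ is fixed by the boundary condition. Since $u=p$ on $\partial\D$,
\[
\int_\D w\,dy=\int_\D(u-p)\times\partial_2u\,dy
=\int_\D(\cQ-p)\times\partial_2\cQ\,dy+O(\delta^{1.8}).
\]
The last integrand equals $-\partial_1\cQ-p\times\partial_2\cQ$. Hence
\[
\int_\D w^\flat dy=-\int_{\partial\D}y\,\cQ^\flat\,|dy|+O(\delta^{1.8})
=-4\pi m+O(\delta^{1.8}).
\]
Let $w_*$ be the constant vector with $w_*^\flat=-4m$ and $w_*^3=0$. We have
shown that
\[
\|w\|^2-16\pi|m|^2=\|w-w_*\|^2+O(\delta^{2.7})
=\int w\cdot\bar DX\,dy+\frac12\int|\eta|^2|w|^2dy+O(\delta^{2.7}).
\]
By \eqref{test} and \eqref{cubic},
$\int\vartheta\|w-w_*\|^2d\tau\les\delta\sqrt\cD+\delta^{2.7}$. Finally,
\[
\int(1-p\cdot u)|w|^2dy\les\|w-w_*\|^2+\delta^2\|u-p\|^2,
\]
and $|m|^2=\mu_0^2+O(\delta^2/\sqrt l)$. This proves \eqref{equi}.
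\end{proof}

\section{The trapping region}\label{s:end}

We set $\tau_n=\tau_0+n$, $\cE_n=\cE(\tau_n)$ and $\mu_n=\mu(\tau_n)$. Suppose
that Proposition~\ref{p:loc} applies on $[\tau_n,\tau_{n+1}]$. Then
$\delta^2=\cE_n\le e^2\cE_{n+1}$ and $\cD=\cE_n-\cE_{n+1}$. By \eqref{equi},
\[
\cE_n\les\cD+\mu_n^2+\sqrt{\cE_n\cD}+\cE_n/\sqrt l .
\]
So $\cE_n\le C_1(\cE_n-\cE_{n+1}+\mu_n^2)$ with an absolute constant $C_1\ge1$.
In other words, there is an absolute $c_0>0$ such that
\begin{equation}\label{dich}
\text{either}\quad\cE_n\le2C_1\mu_n^2\qquad\text{or}\qquad\cE_{n+1}\le e^{-c_0}\cE_n .
\end{equation}
We now fix $\kappa<10^{-3}$ with $4C_0\kappa<c_0$, and take $\nu$ and $C_*$ from
Proposition~\ref{p:flat}. With $c=\kappa\nu$ and $C$ large, \eqref{hyp} implies
\eqref{hyp2}. We keep the notation $\Lambda=\eps^{-\nu}$.

\subsection{Entering the region}
We first check that
\begin{equation}\label{E0}
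\cE_0\les\eps^2\ell .
\end{equation}
On the part of $\cH_{\tau_0}$ where $r\ge2R$ we have $u=Q(x)$. There
$|w|\les\eps$ and $|u_\tau|\les1/r$, while
$\sigma^2dy=t_0^{-1}(t_0^2+r^2)^{-1/2}dx$. So this part contributes
$O(\eps^2\ell)$. On the remaining part, $\cH_{\tau_0}$ is a graph over the $x$
plane with slope $O(\eps)$, and $x\mapsto y$ is conformal up to $O(\eps^2)$. The
density of $\cE$ is therefore bounded by a multiple of
$(|u_t|^2+|w|^2+\eps^2e)\,dx$, where $w$ is now the flat gauge derivative. By
\eqref{excess} and the conservation of energy, its integral is $O(\eps^2)$.

Next we compare the two notions of scale. Let $t$ be a time with center $a(t)$
and scale $\lambda(t)$. Suppose that, above the disc $B=B(a(t),\lambda(t))$, the
hyperboloid $\cH_\tau$ stays within vertical distance $O(\lambda(t))$ of the
time $t$. Then
\begin{equation}\label{scales}
\mu(\tau)\approx\lambda(t)\,e^{-\tau},
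\end{equation}
and the center of $u(\tau)$ is within $O(\mu(\tau))$ of the image of $B$ in
$\D$. Indeed, by \eqref{small} the restrictions of $u$ to the two surfaces
differ by $O(\eps\lambda)$ in $L^2(B)$. By \eqref{rough}, the map $x\mapsto y$ is
bi-Lipschitz on $B$ with factor $\approx e^{-\tau}$. So $u(\tau)$ has
oscillation $\ges1$ on a disc of radius $\approx\lambda e^{-\tau}$ near the
origin, and Lemma~\ref{l:osc} applies.

Let $e^{\tau_*}=t_0+t_*$. For $\tau\le\tau_*$, the part of $\cH_\tau$ where
$r\le R+t$ lies in the strip $t\les e^{2\tau_*}/t_0\les\Lambda^{2/3}/\eps$. So
$u$ is smooth on these hyperboloids by Proposition~\ref{p:flat}. We apply
\eqref{scales} with $t=e^\tau-t_0$. This is allowed, since the vertical distance
is $O(\eps\Lambda^2)$. We obtain
\[
\mu(\tau)\ges\eps\Lambda^{-2}\quad(\tau_0\le\tau\le\tau_*),\qquad
\mu(\tau_*)\ges\eps\,(\eps t_*)^{-C_0\kappa}.
\]
By the first bound and \eqref{E0}, Proposition~\ref{p:loc} applies on the unit
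intervals in $[\tau_0,\tau_*]$. If the second alternative in \eqref{dich} held
on all of them, we would have
\[
\eps^2(\eps t_*)^{-2C_0\kappa}\les\mu(\tau_*)^2\les\cE(\tau_*)
\les\eps^2\ell\,(\eps t_*)^{-c_0}.
\]
This is impossible, because $\eps t_*\ge\Lambda^{1/4}$. Hence there is $n_0$
with $\cE_{n_0}\le2C_1\mu_{n_0}^2$.

\subsection{Staying in the region}
We show by induction that for all $n\ge n_0$ the solution is smooth up to
$\cH_{\tau_n}$, and
\begin{equation}\label{trap}
\cE_n\le4C_1\mu_n^2 .
\end{equation}
Assume this for some $n$, and let $\delta^2=\cE_n$ and $l=\log(1/\delta)$. As
long as $\tau\le\tau_{n+1}$, the solution is smooth and $\mu\ge\delta^{1.01}$,
Proposition~\ref{p:loc} a) gives
\begin{equation}\label{slow}
\mu(\tau)=\mu_n\big(1+O(l^{-1/2})\big)\approx\delta .
\end{equation}
This improves the assumption on $\mu$.

The bound \eqref{slow} also prevents singularities. Suppose that $u$ is smooth
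below $\cH_{\tau_+}$, with $\tau_+\le\tau_{n+1}$, and consider a point of
$\cH_{\tau_+}$. After a Lorentz transformation it corresponds to $y=0$. For
$\tau<\tau_+$, the energy of $u$ on $\cH_\tau\cap\{|y|\le s\}$ is
$O(\delta^2+s^2/\delta^2)$, which is small if $s\ll\delta$. By the energy
inequality, the sections of the backward light cone from our point have small
energy near its tip. So Theorem~\ref{t:tao} extends $u$ across the point. Only a
compact part of $\cH_{\tau_+}$ has to be considered. Thus $u$ is smooth up to
$\cH_{\tau_{n+1}}$, and \eqref{slow} holds there.

Now \eqref{dich} shows that
$\cE_{n+1}\le4C_1\mu_n^2\max(\frac12,e^{-c_0})$. By \eqref{slow} this gives
\eqref{trap} for $n+1$.

\subsection{The rate}
For $n>n_0$ we have $\cE_n\approx\mu_n^2$, and Proposition~\ref{p:loc} applies on
$[\tau_{n-1},\tau_{n+2}]$. Let $l_n=\log(1/\mu_n)$ and $\cN_n=(N+N')(\tau_n)$.
Since $|N'|\le2\sqrt{N\cE}$, the formula \eqref{Nmu} gives
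\[
\cN_n=16\pi\mu_n^2\,l_n\big(1+O(l_n^{-1/2})\big).
\]
We integrate \eqref{Nid} over $[\tau_n,\tau_{n+1}]$ and use \eqref{equi}:
\[
\cN_{n+1}-\cN_n=-16\pi\mu_n^2\big(1+O(d_n+l_n^{-1/2})\big),\qquad
d_n^2:=1-\frac{\cE_{n+2}}{\cE_{n-1}}\le\log\frac{\cE_{n-1}}{\cE_{n+2}} .
\]
Hence $Y_n=-\log\cN_n=2l_n+O(\log l_n)$ satisfies
\begin{equation}\label{rec}
Y_{n+1}^2-Y_n^2=4+O(d_n+l_n^{-1/2}).
\end{equation}
As $d_n\le1$, it follows that $l_n\les\sqrt n$ for large $n$. Then
$\sum_{k\le n}d_k^2\les l_{n+2}\les\sqrt n$, so
$\sum_{k\le n}d_k\les n^{3/4}$. Each $l_k^{-1/2}$ is small, so \eqref{rec} now
gives $l_n\ges\sqrt n$ for large $n$. Summing \eqref{rec} once more, we get
$Y_n^2=4n+O(n^{3/4})$. Together with \eqref{slow}, this shows that
\begin{equation}\label{mulaw}
\log\frac1{\mu(\tau)}=\sqrt\tau+O(\tau^{1/4}),\qquad\cE(\tau)\approx\mu(\tau)^2,
\qquad\tau\to\infty .
\end{equation}

\subsection{Conclusion}

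\begin{proof}[Proof of Theorem~\ref{t:main}]
Every point with $t\ge0$ lies below some $\cH_{\tau_n}$. So $u$ is smooth on
$[0,\infty)\times\R^2$. For large $t$, let $\cH_\tau$ be the hyperboloid through
$(t,a(t))$. By \eqref{rough} we have $e^\tau\approx t$. The hyperboloid has slope
less than one, so \eqref{scales} applies, and \eqref{mulaw} becomes \eqref{law}.

By \eqref{mulaw} the series $\sum\sqrt{\cE_n}$ converges. So, by
Proposition~\ref{p:loc} a), the center of $u(\tau)$ converges to a point of
$\D$. The $y$ coordinate of $(t,a(t))$ is within $O(\mu)$ of that center, so it
converges too. Since $a(t)/(t+t_0)=2y/(1+|y|^2)$, the ratio $a(t)/t$ has a limit.
\end{proof}

\begin{remark}
By \eqref{mulaw} and Theorem~\ref{t:rig}, the restriction of $u$ to $\cH_\tau$
converges to the soliton family in the energy norm of the hyperbolic plane, at
the rate $e^{-(1+o(1))\sqrt\tau}$. The factor $e^{-\sqrt{\log t}}$ in \eqref{law}
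is the same as the one in the blow-up law \eqref{rr}.
\end{remark}

\end{document}
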